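\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title{Minimal Models and Deformation Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Primary: 14A22; Secondary: 14E30, 53D55, 16S38.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mcal{O}}
\newcommand{\cA}{\mcal{A}}
\newcommand{\cC}{\mcal{C}}
\newcommand{\cD}{\mcal{D}}
\newcommand{\cL}{\mcal{L}}
\newcommand{\cM}{\mcal{M}}
\newcommand{\cX}{\mcal{X}}
\newcommand{\cZ}{\mcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
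\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Ass}{\opn{Ass}}
\newcommand{\Pois}{\opn{Pois}}
\newcommand{\boplus}{\bigoplus\nolimits}

\begin{document}

\begin{abstract}
We show that the minimal model program can be run on noncommutative
deformations of projective varieties, in every dimension. The main point is
that deformation quantizations extend across flips. We deduce a noncommutative
version of the invariance of adjoint plurigenera. We also prove that a polarized
deformation of a smooth projective variety either has a commutative structure
sheaf, or is birational to a noncommutative Fano fibration.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a projective variety over $\C$. An {\em associative deformation} of
$\OO_X$ is a sheaf $\cA$ of flat complete $\C[[\hbar]]$-algebras with
$\cA / \hbar \cA = \OO_X$. A {\em twisted} deformation is the stack version of
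this notion. Following a proposal of Kontsevich \cite{Ko}, and using the mixed
resolutions of \cite{Ye1}, Yekutieli \cite{Ye2} classified the twisted
associative deformations of a smooth variety in terms of Poisson deformations.
This supplies noncommutative varieties of all dimensions. Our subject is their
birational geometry.

The birational classification of noncommutative varieties is a problem that
goes back to Artin \cite{Ar2}. In the commutative case the basic tool is the
minimal model program. Its steps are divisorial contractions, flips and Mori
fibrations. A deformation can be pushed forward along a contraction or a Mori
fibration. The difficulty is a flip $X \to Z \leftarrow X^+$, where the
deformation has to be extended over a subvariety of $X^+$ that is not present in
$X$.

\begin{thm} \label{thm0.1}
Let $X$ be a $\Q$-factorial terminal projective variety, and let $\bA$ be a
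twisted associative deformation of $\OO_X$.
\begin{enumerate}
\item Let $X \to Z \leftarrow X^+$ be a flip or a flop. There is a twisted
associative deformation $\bA^+$ of $\OO_{X^+}$, unique up to equivalence, that
is equivalent to $\bA$ over the smooth locus of $Z$.
\item Let $f : X \to X'$ be a divisorial contraction or a Mori fibration. Then
$f_* \bA$ is a twisted associative deformation of $\OO_{X'}$.
\item If $\bA$ is a sheaf of algebras, then so are $\bA^+$ and $f_* \bA$.
\end{enumerate}
Thus $\bA$ can be carried along every run of the minimal model program of $X$.
\end{thm}

The proof is in Section \ref{sec3}. One consequence is that birational minimal
models have the same twisted associative deformations (Corollary
\ref{cor.min}). This is what one expects from the conjecture of Bondal, Orlov
and Kawamata that such models are derived equivalent; cf.\ \cite{To}.

A {\em lifting} of a line bundle $M$ is a locally free left $\cA$-module $\cM$
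with an isomorphism $\cM / \hbar \cM \cong M$. Sections of $M$ usually do not
lift to $\cM$. For adjoint bundles they do, whether or not $\HH^1(X, M)$
vanishes.

\begin{thm} \label{thm0.2}
Let $X$ be a smooth projective variety, $L$ an ample divisor, and $a \geq 1$
an integer. Let $\cA$ be any associative deformation of $\OO_X$, and let $\cM$
be any lifting of $\OO_X(a K_X + L)$. Then the homomorphism
\[ \Gamma(X, \cM) \to \Gamma \big( X, \OO_X(a K_X + L) \big) \]
is surjective.
\end{thm}

For commutative families this is Siu's extension theorem \cite{Si} with an ample
twist. We prove it in Section \ref{sec4}.

Here is the application to ring theory. A {\em polarized deformation} of
$(X, L)$ is a pair $(\cA, \cL)$, where $\cL$ is an invertible bimodule lifting
$L$. Every flat graded deformation of the section ring of $L$ gives such a
pair. The {\em function field} of the pair is the degree $0$ part of the graded
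quotient ring of $\boplus_k \Gamma(X, \cL^{\otimes k})$. It is a division algebra
over $\C((\hbar))$. There is also a canonical bimodule $\omega$, lifting $K_X$.
For $a, b \geq 1$ define the {\em adjoint algebra}
\[ B(a, b) := \boplus_{k \geq 0}
\Gamma \big( X, (\omega^{\otimes a} \otimes \cL^{\otimes b})^{\otimes k} \big) .
\]

\begin{thm} \label{thm0.3}
Let $(\cA, \cL)$ be a polarized deformation of a smooth projective variety
$(X, L)$.
\begin{enumerate}
\item Each $B(a, b)$ is a finitely generated noetherian domain, and it is a flat
deformation of the section ring of $a K_X + b L$.
\item The function field of $B(a, b)$ is contained in that of $(\cA, \cL)$. They
are equal if $a K_X + b L$ is big.
\item Assume $\cA$ is not commutative. Then there are adjoint algebras $B$ and
$B'$ such that $B$ has the same function field as $(\cA, \cL)$, and there is a
fibration
\[ g : Y := \opn{Proj}(B / \hbar B) \to T := \opn{Proj}(B' / \hbar B') \]
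with $\dim T < \dim Y$ and with $-K_Y$ ample over $T$. Moreover there is an
associative deformation $\cA_Y$ of $\OO_Y$, agreeing with $\cA$ on a dense open
set, and $g_* \cA_Y$ is an associative deformation of $\OO_T$.
\end{enumerate}
\end{thm}

See Section \ref{sec5}. In dimension $3$, for instance, the possibilities are a
deformed Fano threefold, a deformed del Pezzo fibration over a curve, and a
deformed conic fibration over a surface.

Let us say how the flip is handled. On the Poisson side the problem is
commutative, because a Poisson bracket extends over subsets of codimension $2$.
To pass to the Poisson side we need twisted quantization for terminal varieties
(Theorem \ref{thm.term}). We obtain it from Pridham's formality theorem for
local complete intersections \cite{Pr}, using index one covers and a depth
argument.

Earlier work on noncommutative Mori theory is mostly about surfaces. It includes
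Van den Bergh's blowups \cite{VdB}, the minimal surfaces of Rogalski, Sierra and
Stafford \cite{RSS}, the Mori contractions of Chan and Nyman \cite{CN}, and the
program of Chan and Ingalls \cite{CI} for orders. Noncommutative Fano varieties
are studied in \cite{LO}. I know of no earlier general construction of flips for
deformation quantizations. The program of Halpern-Leistner \cite{HL} has a
similar name, but it concerns semiorthogonal decompositions.

Several ideas are borrowed. Pushing deformations forward is due to Wahl
\cite{Wa}. That commutative flips behave well in families is due to Koll\'ar and
Mori \cite{KM1} and to de Fernex and Hacon \cite{dFH}, and Lemma \ref{lem.comm}
is a formal version of their argument. Nakayama \cite{Nk} derived the invariance
of plurigenera from the minimal model program. Extending deformations from the
smooth locus by depth is a method used by Namikawa \cite{Nm} and Losev \cite{Lo}
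for symplectic varieties.

The results concern deformations of commutative varieties, so they do not settle
Artin's problem for arbitrary graded domains. The base $T$ need not be terminal,
and we do not continue the program on it. We also do not treat plurigenera
without an ample twist.

\section{Review of Twisted Deformations} \label{sec1}

All varieties are quasi-projective over $\C$, and $X_{\sm}$ is the smooth locus
of $X$. For birational geometry we follow \cite{KM2}. A terminal variety $X$ has
rational singularities and is smooth in codimension $2$, and $\OO_X(D)$ is
Cohen-Macaulay for every $\Q$-Cartier Weil divisor $D$
\cite[5.18, 5.22, 5.25]{KM2}. We use the Kawamata-Viehweg theorem in the
following form \cite[1-2-5, 1-2-6]{KMM}, and refer to it as {\em KV vanishing}:
if $(X, \Delta)$ is klt, $f : X \to Z$ is projective, and $D$ is a $\Q$-Cartier
Weil divisor with $D - K_X - \Delta$ nef and big over $Z$, then
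$\RR^i f_* \OO_X(D) = 0$ for $i > 0$.

If $N$ is a Cohen-Macaulay sheaf with full support on $U$, and the complement of
the open set $V \subset U$ has codimension $\geq c$, then
\begin{equation} \label{eq.depth}
\HH^i(U, N) \cong \HH^i(V, N) \quad \text{for } i \leq c - 2 .
\end{equation}

We now recall the definitions of \cite{Ye2}. An {\em associative} (resp.\
{\em Poisson}) {\em deformation} of $\OO_U$ is a sheaf $\cA$ of flat,
$\hbar$-adically complete, associative (resp.\ commutative Poisson)
$\C[[\hbar]]$-algebras, with an isomorphism $\cA / \hbar \cA \cong \OO_U$. In the
Poisson case the bracket has values in $\hbar \cA$. A {\em gauge transformation}
is an isomorphism that reduces to the identity of $\OO_U$. The {\em inner gauge
group} is $1 + \hbar \cA$ acting by conjugation (resp.\ $\exp(\hbar \cA)$ acting
by hamiltonian flows).

A {\em twisted deformation} $\bA$ consists of a gerbe on $U$, a deformation
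$\bA(x)$ depending functorially on the local object $x$ of the gerbe, and a
compatible identification of $\opn{Aut}(x)$ with the inner gauge group of
$\bA(x)$. We call $x$ an {\em object of} $\bA$. Objects $x_i$ on the members of
an open covering, together with isomorphisms on the double intersections, give a
{\em descent datum} that determines $\bA$. It consists of the deformations
$\bA(x_i)$, gauge transformations on double intersections, and inner gauge
elements on triple intersections. An untwisted deformation is the same as a
twisted one with a chosen global object.

We write $\Ass(U)$ and $\Pois(U)$ for the sets of equivalence classes of twisted
deformations. Twisted deformations can be restricted to open sets, and pulled
back along \'etale morphisms of smooth varieties. Statements that do not mention
the type of deformation apply to both types.

The inner gauge group has a complete central filtration with quotients $\OO_U$.
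This gives the following obstruction calculus \cite{Ye3}. An object modulo
$\hbar^m$ over an open set $W$ lifts modulo $\hbar^{m+1}$ iff a class in
$\HH^2(W, \OO_W)$ vanishes. For isomorphisms the obstruction is in
$\HH^1(W, \OO_W)$. The classes commute with \'etale pullback, and compatible
sequences of lifts converge. In particular:
\begin{equation} \label{eq.obs}
\begin{aligned}
& \HH^2(W, \OO_W) = 0 \ \Longrightarrow \ \text{there is an object over } W ; \\
& \HH^1(W, \OO_W) = 0 \ \Longrightarrow \
\text{all objects over } W \text{ are isomorphic.}
\end{aligned}
\end{equation}
Similarly, if $\mcal{N}$ is a flat complete sheaf of $\C[[\hbar]]$-modules with
reduction $N$, and $\HH^1(W, N) = 0$, then every section of $N$ over $W$ lifts
to $\mcal{N}$.

Let $\cA$ be an associative deformation and $M$ a line bundle. The local
liftings of $M$ are the objects of a twisted associative deformation $\cA^M$,
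with $\cA^M(\cM) := \mcal{E}nd_{\cA}(\cM)^{\mathrm{op}}$. Its formation commutes
with \'etale pullback.

\begin{lem} \label{lem.hart}
Let $U$ be normal, and let $V \subset U$ be an open set whose complement has
codimension $\geq 2$. Given deformations, liftings or objects on $U$, their
sections, gauge transformations and isomorphisms extend uniquely from $V$ to
$U$.
\end{lem}

\begin{proof}
The local cohomology sheaves of $\OO_U$ along $U - V$ vanish in degrees $0$ and
$1$. By induction so do those of $\cA / \hbar^m \cA$. In the limit we get
$\cA = j_* (\cA|_V)$, where $j$ is the inclusion. The rest follows, since
liftings are locally free and objects are locally isomorphic.
\end{proof}

\begin{dfn}
A morphism $p : U \to Z$ is {\em $1$-acyclic} if $p_* \OO_U = \OO_Z$ and
$\RR^1 p_* \OO_U = 0$. A twisted deformation on $U$ is {\em split over} $Z$ if
$Z$ is covered by open sets $Z_i$ such that there is an object over each
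$p^{-1}(Z_i)$.
\end{dfn}

\begin{lem} \label{lem.push}
Let $p : U \to Z$ be $1$-acyclic.
\begin{enumerate}
\item If $\cA$ is a deformation of $\OO_U$, then $p_* \cA$ is a deformation of
$\OO_Z$.
\item If $\bA$ is split over $Z$, then $p_* \bA$ is a twisted deformation of
$\OO_Z$.
\item If $\RR^2 p_* \OO_U = 0$, then every twisted deformation is split over $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
The sheaf $p_* \cA$ is flat. Over the preimage of an affine open set, sections
of $\OO_U$, and hence of $\cA / \hbar^m \cA$, lift to $\cA$. So $p_* \cA$ is
complete with reduction $\OO_Z$. In (2), the direct image of the gerbe is a stack
which is locally nonempty by assumption, and locally connected by
(\ref{eq.obs}). To its object $x$ we attach $p_* \bA(x)$. Part (3) follows from
(\ref{eq.obs}).
\end{proof}

\section{Quantization of Terminal Varieties} \label{sec2}

We start from the following theorem. For smooth varieties a bijection of this
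kind is the main result of \cite{Ye2}.

\begin{thm}[Pridham \cite{Pr}] \label{thm.pr}
For every local complete intersection variety $U$ there is a bijection
$Q_U : \Pois(U) \to \Ass(U)$. These bijections commute with restriction to open
sets, and with \'etale pullback between smooth varieties.
\end{thm}

Let us explain how this is read off from \cite{Pr}. Fix an even associator. For
an algebra $C$ with perfect cotangent complex, Pridham constructs a
quasi-isomorphism of DG Lie algebras between the shifted Hochschild complex of
$C$ and
\[ \boplus_{p \geq 0} \opn{RHom}_C(\mathrm{L} \Omega^p_C, C)[1 - p] . \]
It is natural for \'etale morphisms. The $p$-th summand has cohomology in degrees
$\geq p - 1$, so the direct sum agrees with the product, and the Maurer-Cartan
spaces over $\hbar \C[[\hbar]]$ are $2$-groupoids. On the Hochschild side this
$2$-groupoid consists of associative deformations, gauge transformations and
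inner gauge elements. On the other side, the summands with $p \geq 1$ form the
deformation complex of $C$ as a Poisson algebra with zero bracket, and the
summand $p = 0$ supplies the inner gauge groups. Descent along an affine covering
gives $Q_U$.

Now let $X$ be terminal. By (\ref{eq.depth}) the inclusion $j : X_{\sm} \to X$ is
$1$-acyclic. For a twisted deformation $\bA$ on $X$, the morphism of gerbes
$\bA \to j_* (\bA|_{X_{\sm}})$ is fully faithful by Lemma \ref{lem.hart}, and so
it is an equivalence. Together with Lemma \ref{lem.push} this gives
\begin{equation} \label{eq.sm}
\Ass(X) = \{ \bA \in \Ass(X_{\sm}) \mid \bA \text{ is split over } X \} ,
\end{equation}
and likewise for $\Pois(X)$.

Let $D$ be a $\Q$-Cartier Weil divisor. After replacing $X$ with a small affine
open set, we have the index one cover $\tilde{X} \to X$ of $D$. It is finite, it
is \'etale over $X_{\sm}$, the pullback of $D$ is principal, and $\tilde{X}$ is
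terminal \cite[5.19--5.21]{KM2}. Let $\tilde{V} \subset \tilde{X}$ be the
preimage of $X_{\sm}$.

\begin{lem} \label{lem.cover}
A twisted deformation on $X_{\sm}$ has a global object iff its pullback to
$\tilde{V}$ has one.
\end{lem}

\begin{proof}
Suppose $y$ is an object over $\tilde{V}$, and $x$ is an object modulo $\hbar^m$
over $X_{\sm}$. By (\ref{eq.depth}) we have $\HH^1(\tilde{V}, \OO) = 0$. So the
pullback of $x$ is isomorphic to the reduction of $y$, and therefore it lifts.
The obstruction to lifting $x$ thus lies in the kernel of
$\HH^2(X_{\sm}, \OO) \to \HH^2(\tilde{V}, \OO)$. The trace shows that this kernel
is zero. Now use induction on $m$. The converse is clear.
\end{proof}

\begin{cor} \label{cor.weil}
Let $\cA$ be an associative deformation on a terminal variety $X$, and let $D$
be a $\Q$-Cartier Weil divisor. Then the twisted deformation $\cA^{\OO(D)}$ on
$X_{\sm}$ extends to $X$.
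\end{cor}

\begin{proof}
On the index one cover of $D$ the free module is a lifting. Apply Lemma
\ref{lem.cover} and (\ref{eq.sm}).
\end{proof}

\begin{thm} \label{thm.term}
For a terminal variety $X$, the bijection $Q_{X_{\sm}}$ restricts to a bijection
$Q_X : \Pois(X) \to \Ass(X)$.
\end{thm}

\begin{proof}
By (\ref{eq.sm}) we must show that $\bP \in \Pois(X_{\sm})$ is split over $X$ iff
$Q(\bP)$ is. This is a local question. So we may assume that $X$ is affine, and
that we have the index one cover $\tilde{X}$ of $K_X$. It is terminal and
Gorenstein, of dimension $n$ say. There is nothing to prove if $n \leq 2$.

Let $Y \subset \tilde{X}$ be the local complete intersection locus. Its
complement has codimension $\geq 4$. Indeed, the intersection of $\tilde{X}$ with
$n - 3$ general hyperplanes is a terminal Gorenstein threefold. By Reid's theorem
\cite[5.38]{KM2} it has hypersurface singularities. Along this threefold the
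embedding dimension of $\tilde{X}$ is therefore at most $n + 1$, so the threefold
is contained in $Y$. From (\ref{eq.depth}) we get $\HH^2(Y, \OO_Y) = 0$.

Suppose $\bP$ has a global object. Its pullback is then the class of an untwisted
deformation on $\tilde{V}$. The inclusion $\tilde{V} \to Y$ is $1$-acyclic, so
this deformation extends to $Y$ by Lemma \ref{lem.push}. Apply $Q_Y$ to the
extension. The result has a global object by (\ref{eq.obs}), and its restriction
to $\tilde{V}$ is the pullback of $Q(\bP)$. By Lemma \ref{lem.cover}, $Q(\bP)$
has a global object. The same argument with $Q^{-1}$ proves the converse.
\end{proof}

\section{Flips and Flops} \label{sec3}

In this section we consider small projective birational morphisms of normal
varieties
\[ X \xrightarrow{\ f \ } Z \xleftarrow{\ f^+ } X^+ , \]
with $X$ terminal. We assume there is an $f$-ample Cartier divisor $H$, such that
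the strict transform of $-H$ is $\Q$-Cartier and $f^+$-ample, and such that
$K_X + \lambda H$ is $\Q$-linearly trivial over $Z$ for some rational
$\lambda \geq 0$. This covers flips ($\lambda > 0$) and flops ($\lambda = 0$).

The variety $X^+$ is terminal \cite[3.38]{KM2}. By KV vanishing
$\RR^i f_* \OO_X = 0$ for $i > 0$. Hence $Z$ has rational singularities, so it is
Cohen-Macaulay, and $\RR^i f^+_* \OO_{X^+} = 0$ for $i > 0$.

Put $V := Z_{\sm}$. Both $f$ and $f^+$ are isomorphisms over $V$, and we view $V$
as an open set of $X$ and of $X^+$, with complement of codimension $\geq 2$. The
set $Z - V$ is contained in the union of the images of the singular locus of $X$
and of the exceptional locus of $f$. So it has codimension $\geq 3$, and
\begin{equation} \label{eq.V}
\HH^1(V \cap Z', \OO) = 0 \quad \text{for every affine open set } Z' \subset Z .
\end{equation}

\begin{lem} \label{lem.ext}
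The following assertions hold for $X$, and also for $X^+$.
\begin{enumerate}
\item A twisted deformation on $X$ is determined up to equivalence by its
restriction to $V$, and each of its objects over $V$ extends to $X$.
\item Let $\bB$ be a twisted deformation on $V$. Suppose there is an affine open
covering $\{ Z_i \}$ of $Z$, and objects $y_i$ over $V \cap Z_i$, such that each
$\bB(y_i)$ extends to a deformation on $f^{-1}(Z_i)$. Then $\bB$ extends to $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take an affine open covering $\{ Z_i \}$. By (\ref{eq.obs}) there are objects
$x_i$ over $f^{-1}(Z_i)$, which are isomorphic on the overlaps. They give a
descent datum. By (\ref{eq.V}), objects over $V \cap Z_i$ are unique up to
isomorphism. So an equivalence over $V$ between two twisted deformations gives an
equivalence over $V$ between their descent data. It extends to $X$ by Lemma
\ref{lem.hart}.

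Given an object $y$ over $V$, choose isomorphisms $u_i : y \to x_i$ over
$V \cap Z_i$. The isomorphisms $u_j u_i^{-1}$ extend to $f^{-1}(Z_i \cap Z_j)$,
and they glue the $x_i$ to an extension of $y$.

\medskip \noindent
(2) By (\ref{eq.V}) the $y_i$ are isomorphic on the overlaps. The resulting
descent datum extends by Lemma \ref{lem.hart}.
\end{proof}

The next lemma is about commutative deformations, with no bracket.

\begin{lem} \label{lem.comm}
Assume $Z$ is affine. Let $\cC$ be a commutative deformation of $\OO_X$, and let
$\iota : V \to X^+$ be the inclusion. Then $\iota_* (\cC|_V)$ is a deformation of
$\OO_{X^+}$.
\end{lem}

\begin{proof}
It is enough to prove that for every $N \geq 1$ and every affine open set
$W \subset X^+$ the homomorphism
\[ \rho : \Gamma(W \cap V, \cC / \hbar^N \cC) \to
\Gamma(W \cap V, \OO) = \Gamma(W, \OO) \]
is surjective. For then, by induction, the transition maps between the modules on
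the left are surjective, and their limit is flat and complete with reduction
$\Gamma(W, \OO)$. The cokernel of $\rho$ is a $\Gamma(Z, \OO_Z)$-module. We fix a
closed point $z \in Z$, and show that the cokernel vanishes at $z$.

\medskip \noindent
Step 1: approximation. Replacing $H$ with a multiple, we can write
\[ \boplus_{m \geq 0} \Gamma(X, \OO_X(m H)) = \C[x][y] / (g_1, \ldots, g_r) , \]
with variables $x = (x_1, \ldots, x_d)$ of degree $0$ and
$y = (y_0, \ldots, y_e)$ of degree $1$. Choose finitely many homogeneous
relations $\sum_i p_{ki} g_i = 0$ that generate all the syzygies.

Since $\HH^2(X, \OO_X) = 0$, the bundle $\OO_X(H)$ has a lifting $\mcal{H}$ to
$\cC$. By KV vanishing $\HH^1(X, \OO_X(m H)) = 0$ for $m \geq 0$. So the section
ring of $\mcal{H}$ is a flat deformation of the ring above, complete in each
degree. It is the quotient of $\C[x][[\hbar]][y]$ by homogeneous lifts $G_i$ of
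the $g_i$, and the syzygies lift to relations $\sum_i P_{ki} G_i = 0$.

Write $G_i = G_i^0 + \hbar^N G_i^1$ and $P_{ki} = P_{ki}^0 + \hbar^N P_{ki}^1$,
where $G_i^0$ and $P_{ki}^0$ are polynomials. The relations form a finite system
of polynomial equations for the coefficients of $G_i^1$ and $P_{ki}^1$. By Artin
approximation \cite{Ar1} this system has a solution on an affine \'etale
neighborhood $(S, s)$ of the point $(z, 0)$ of $\opn{Spec} \C[x, \hbar]$. Let
$\cX \subset \mathbb{P}^e_S$ be defined by the new $G_i$.

Because the syzygies lift, $\hbar$ is not a zero divisor on $\cX$. Modulo
$\hbar^N$, the scheme $\cX$ is the base change of $(X, \cC / \hbar^N \cC)$ to
$S$. In particular the divisor $X' := \{ \hbar = 0 \}$ equals $X \times_Z Z'$,
where $Z' \subset S$ is an \'etale neighborhood of $z$.

\medskip \noindent
Step 2: the flip of the total space. The morphism $\cX \to S$ is proper, with
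connected fiber over $s$. We shrink $S$ around $s$ whenever necessary. Then $X'$
is a terminal variety, and $\cX$ is a normal variety with canonical singularities
\cite{Ka1}. In particular $K_{\cX}$ is $\Q$-Cartier.

Let $\phi : \cX \to \cZ$ be the Stein factorization of $\cX \to S$. The union of
its positive dimensional fibers meets $X'$ in the exceptional locus of
$X' \to Z'$, which has codimension $\geq 2$ in $X'$. So after shrinking, $\phi$
is small and birational.

Since $\cZ$ is affine, and $\phi$ is an isomorphism at the generic point of $X'$,
there is an effective Cartier divisor $\Delta$ in the class of $\OO_{\cX}(-1)$
that does not contain $X'$. For small rational $\epsilon > 0$ the pair
$(X', \epsilon \Delta|_{X'})$ is terminal. By inversion of adjunction
\cite[5.50]{KM2} we may assume that $(\cX, X' + \epsilon \Delta)$ is plt. On the
fiber over $s$ the divisor $-(K_{\cX} + \epsilon \Delta)$ is numerically
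equivalent to $(\lambda + \epsilon) H$, so we may also assume that it is
$\phi$-ample.

By \cite[Theorem 1.2]{BCHM} the klt pair $(\cX, \epsilon \Delta)$ has a log
canonical model $\cX^+$ over $\cZ$. The morphism $\cX^+ \to \cZ$ is small, and it
is an isomorphism wherever $\phi$ is.

\medskip \noindent
Step 3: the special fiber. Let $Y \subset \cX^+$ be the divisor of $\hbar$. It is
the strict transform of $X'$. Let $p$ and $q$ be the projections from a common log
resolution to $\cX$ and $\cX^+$. By the negativity lemma \cite[3.38]{KM2} the
divisor
\[ p^* (K_{\cX} + X' + \epsilon \Delta) -
q^* (K_{\cX^+} + Y + \epsilon \Delta^+) \]
is effective and exceptional. So $(\cX^+, Y + \epsilon \Delta^+)$ is plt, and $Y$
is normal \cite[5.51]{KM2}. Adjunction gives
$(K_{\cX^+} + Y + \epsilon \Delta^+)|_Y = K_Y + \Theta$ with $\Theta \geq 0$.
Restricting the displayed divisor to the strict transform of $X'$, we get the
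inequality of discrepancies
\[ a(E; X', \epsilon \Delta|_{X'}) \leq a(E; Y, \Theta) \]
for every divisor $E$ over $X'$.

Suppose a prime divisor $E \subset Y$ is exceptional over $Z'$. Then it is
exceptional over $X'$, because $X' \to Z'$ is small. The left side is then
positive and the right side is not, which is absurd. So $Y \to Z'$ is small. The
relatively ample divisor $K_Y + \Theta$ is the strict transform of
$K_{X'} + \epsilon \Delta|_{X'}$, which is $\Q$-linearly equivalent to
$-(\lambda + \epsilon) H$ over $Z'$. Therefore
\[ Y = \opn{Proj}_{Z'} \boplus_{m \geq 0} \OO_{Z'}(-m f_* H)
= X^+ \times_Z Z' . \]

Thus $\cX^+$ modulo $\hbar^N$ is a flat deformation of $X^+ \times_Z Z'$, and over
$V \times_Z Z'$ it is the base change of $\cC / \hbar^N \cC$. Functions on the
affine scheme $W \times_Z Z'$ lift to this deformation. So $\rho$ becomes
surjective after the flat base change to $S$, and its cokernel vanishes at $z$.
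\end{proof}

\begin{thm} \label{thm.flip}
Let $\bA$ be a twisted associative deformation of $\OO_X$. Then $\bA|_V$ extends
to a twisted associative deformation $\bA^+$ of $\OO_{X^+}$, uniquely up to
equivalence. An untwisted deformation extends to an untwisted deformation.
\end{thm}

\begin{proof}
By Theorem \ref{thm.term} we can write $\bA = Q_X(\bP)$. Take an affine open
covering $\{ Z_i \}$ of $Z$, and objects $x_i$ of $\bP$ over $f^{-1}(Z_i)$. By
Lemma \ref{lem.comm}, the direct image of $\bP(x_i)|_{V \cap Z_i}$ is a
commutative deformation on $(f^+)^{-1}(Z_i)$. Being a direct image, it inherits
the Poisson bracket. So by Lemma \ref{lem.ext}(2), $\bP|_V$ extends to some
$\bP^+ \in \Pois(X^+)$.

Define $\bA^+ := Q_{X^+}(\bP^+)$. Then
$\bA^+|_V = Q_V(\bP|_V) = \bA|_V$ in $\Ass(V)$. The remaining assertions follow
from Lemma \ref{lem.ext}(1).
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm0.1}}]
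For flips and flops this is Theorem \ref{thm.flip}. If $f$ is a divisorial
contraction or a Mori fibration, then $-K_X$ is $f$-ample. So
$\RR^i f_* \OO_X = 0$ for $i > 0$, and Lemma \ref{lem.push} applies.
\end{proof}

\begin{cor} \label{cor.min}
Let $X$ and $X'$ be birational $\Q$-factorial terminal projective varieties with
nef canonical divisors. There is a bijection $\Ass(X) \cong \Ass(X')$, under which
corresponding deformations agree away from subsets of codimension $\geq 2$.
\end{cor}

\begin{proof}
The birational map is a composition of flops \cite{Ka2}. The inverse of a flop is
a flop, so Theorem \ref{thm.flip} applies in both directions.
\end{proof}

\section{Adjoint Sections} \label{sec4}

Along the minimal model program a Cartier divisor becomes a Weil divisor. For
this reason we work with liftings on the smooth locus.

\begin{lem} \label{lem.step}
Let $X$ be a $\Q$-factorial terminal projective variety, and $D$ a Weil divisor.
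Let $X \dashrightarrow X'$ be the flip or the divisorial contraction of an
extremal ray on which both $K_X$ and $D$ are negative, and let $D'$ be the
transform of $D$. Let $\cA$ be an associative deformation of $\OO_X$, and let
$\cA'$ be the induced deformation of $\OO_{X'}$. Let $V$ be the largest open
subset of $X_{\sm}$ on which $X \dashrightarrow X'$ is an isomorphism. Then for
every lifting $\cM$ of $\OO(D)$ on $X_{\sm}$:
\begin{enumerate}
\item $\cM|_V$ extends to a lifting $\cM'$ of $\OO(D')$ on $X'_{\sm}$.
\item $\Gamma(X_{\sm}, \cM) = \Gamma(V, \cM)$.
\end{enumerate}
\end{lem}

\begin{proof}
First consider a flip. By Corollary \ref{cor.weil} the twisted deformation
$(\cA')^{\OO(D')}$ extends to $X'$. The lifting $\cM|_V$ is one of its objects
over $V$, so it extends by Lemma \ref{lem.ext}(1). Assertion (2) is Lemma
\ref{lem.hart}.

Now let $f : X \to X'$ contract the prime divisor $E$, so that
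$V = X_{\sm} - E$. The divisor $-E$ is $f$-ample, and
\[ K_X = f^* K_{X'} + \alpha E , \qquad D = f^* D' + \delta E \]
with $\alpha, \delta > 0$.

\medskip \noindent
(1) Let $U \subset X'_{\sm}$ be an affine open set that meets $f(E)$, and on
which $D'$ is principal. If there is no such set we are done. Otherwise $\alpha$
and $\delta$ are integers. Put $W := f^{-1}(U) \cap X_{\sm}$. A generator of
$\OO_U(D')$ identifies $\OO_W(D)$ with $\OO_W(\delta E)$.

Since $\alpha \geq 1$, the divisor $E - K_X$ is $f$-nef. By KV vanishing and
(\ref{eq.depth}) we get $\HH^1(W, \OO(E)) = 0$. By Corollary \ref{cor.weil}, and
because $\HH^2(f^{-1}(U), \OO) = 0$, each $\OO_W(k E)$ has a lifting
$\mcal{E}_k$. We take $\mcal{E}_0 := \cA|_W$ and $\mcal{E}_{\delta} := \cM|_W$.

The sheaf $\mcal{H}om_{\cA}(\mcal{E}_k, \mcal{E}_{k+1})$ is flat and complete,
with reduction $\OO_W(E)$. So the canonical section of $\OO_W(E)$ lifts to a
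homomorphism $\mcal{E}_k \to \mcal{E}_{k+1}$, which is an isomorphism away from
$E$. Composing these, we obtain a basis of $\cM$ on $U \cap V$ that lifts the
generator of $\OO_U(D')$. By Lemma \ref{lem.hart}, the direct image of $\cM|_V$ in
$X'_{\sm}$ is then a lifting of $\OO(D')$.

\medskip \noindent
(2) It suffices to show that $\HH^i_E(X_{\sm}, \OO(D)) = 0$ for $i = 0, 1$, since
the same will then hold for every $\cM / \hbar^m \cM$. The case $i = 0$ is clear.
The leading polar term of a nonzero class in degree $1$ is a nonzero section of
$\OO(D + k E)$ on $E \cap X_{\sm}$, for some $k \geq 1$. Choose $r \geq 1$ such
that $r (D + k E)$ is Cartier. The complement of $E \cap X_{\sm}$ in $E$ has
codimension $\geq 2$, so the $r$-th power of this section extends to the
normalization of $E$. But $E$ is covered by contracted curves, and $D + k E$ is
negative on all of them. This is a contradiction.
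\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm0.2}}]
Put $D := a K_X + L$, and let $s$ be a nonzero section of $\OO_X(D)$. Choose
$\Delta \sim_{\Q} \frac{1}{a} L$ such that $(X, \Delta)$ is klt. Run the
$(K_X + \Delta)$-minimal model program with scaling of $L$. By
\cite[Corollary 1.4.2]{BCHM} it is a finite sequence
\[ X = X_0 \dashrightarrow X_1 \dashrightarrow \cdots \dashrightarrow X_m , \]
and $D_m$ is nef. Here subscripts denote transforms. On the ray contracted at
step $i$ the divisor $D_i$ is negative, and $D_i + t L_i$ is zero for some
$t > 0$. So $L_i$ is positive on this ray, and $K_{X_i}$ is negative. Hence all
the $X_i$ are terminal, and Lemma \ref{lem.step} applies at each step. We obtain
deformations $\cA_i$, and liftings $\cM_i$ of $\OO(D_i)$ on $(X_i)_{\sm}$.

The pair $(X_m, \Delta_m)$ is klt and $\Delta_m$ is big. So
$\Delta_m \sim_{\Q} G + \Theta$, with $G$ ample and $(X_m, \Theta)$ klt. Then
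\[ D_m - K_{X_m} - \Theta \sim_{\Q} \tfrac{a - 1}{a} D_m + G \]
is ample. By KV vanishing and (\ref{eq.depth}) we have
$\HH^1 \big( (X_m)_{\sm}, \OO(D_m) \big) = 0$. So the transform of $s$ lifts to a
section of $\cM_m$. Applying Lemma \ref{lem.step}(2) repeatedly, we carry this
lift back to a section of $\cM$ on $X$. Its reduction equals $s$ on a dense open
set, and hence everywhere.
\end{proof}

\section{Noncommutative Fano Fibrations} \label{sec5}

Let $X$ be a smooth projective variety of dimension $n$, and let $\cA$ be an
associative deformation of $\OO_X$. An {\em invertible lifting} of a line bundle
$M$ is a $\C[[\hbar]]$-central $\cA$-bimodule, locally free on each side, whose
reduction is the symmetric bimodule $M$. Invertible liftings are closed under
tensor products and duals.

The sheaf $\mcal{E}xt^n_{\cA^{\mathrm{e}}}(\cA, \cA^{\mathrm{e}})$, where
$\cA^{\mathrm{e}}$ is the completed enveloping algebra on $X \times X$, is an
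invertible lifting of $\OO_X(-K_X)$. This holds because modulo $\hbar$ the
$\mcal{E}xt$ sheaves are concentrated in degree $n$; cf.\
\cite[Section 2.5]{KS}. Its inverse is the {\em canonical bimodule} $\omega$.

Let $\eta$ be the generic point of $X$. The ring
\[ \mcal{K} := \big( \lim_{\leftarrow m} \, (\cA / \hbar^m \cA)_{\eta} \big)
[\hbar^{-1}] \]
is a division algebra. The global sections of a lifting embed in a
one-dimensional left $\mcal{K}$-vector space. So for sections $s$ and $t \neq 0$
there is a unique element $s / t \in \mcal{K}$ with $s = (s / t) \, t$. For an
invertible lifting $\cD$ define
\[ F(\cD) := \{ s / t \mid s, t \in \Gamma(X, \cD^{\otimes k}), \
t \neq 0, \ k \geq 0 \} \subset \mcal{K} . \]
When $\boplus_k \Gamma(X, \cD^{\otimes k})$ is a noetherian domain, $F(\cD)$ is
its function field. If $u$ is a nonzero section of another invertible lifting,
then
\begin{equation} \label{eq.frac}
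(s \otimes u) / (t \otimes u) = s / t .
\end{equation}

\begin{lem} \label{lem.unir}
Suppose an ample line bundle $L$ has an invertible lifting $\cL$. If $K_X$ is
pseudo-effective, then $\cA$ is commutative.
\end{lem}

\begin{proof}
Suppose not, and let $m \geq 1$ be the largest integer such that
$\cA / \hbar^m \cA$ is commutative. The commutator divided by $\hbar^m$ induces a
nonzero Poisson bivector $\pi$ on $X$. The product $\frac{1}{2} (a b + b a)$ is
associative modulo $\hbar^{2m}$, so it makes $\cA / \hbar^{m+1} \cA$ into a
commutative deformation $\cC$.

Let $\mcal{N}$ be a line bundle over $\cA / \hbar^m \cA = \cC / \hbar^m \cC$, with
reduction $M$. Lift its transition functions, and multiply them using each of the
two products. This shows that the obstructions to lifting $\mcal{N}$ one step
further are related by
\[ o_{\cA}(\mcal{N}) = o_{\cC}(\mcal{N}) +
\gamma \, \langle \pi, c_1(M)^2 \rangle \in \HH^2(X, \OO_X) . \]
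Here $c_1(M) \in \HH^1(X, \Omega^1_X)$, and $\gamma$ is a nonzero universal
constant. The map $o_{\cC}$ is additive. It vanishes when $M$ is trivial, by the
exponential map and the fact that $\HH^1$ of the structure sheaf commutes with
base change \cite[5.5]{De}. So $o_{\cC}(\mcal{N})$ depends only on $M$. Both $\cL$
and $\cL^{\otimes 2}$ are unobstructed as left modules. Comparing the linear and
the quadratic terms, we get $\langle \pi, c_1(L)^2 \rangle = 0$.

Let $2r$ be the generic rank of $\pi$. We now use two results of Loray, Pereira
and Touzet \cite[Theorem 1 and Section 5]{LPT} on projective manifolds with
pseudo-effective canonical class. First, a nonzero polyvector field vanishes
nowhere. Second, a foliation with trivial first Chern class is a direct summand of
the tangent bundle. Apply the first to $\pi^r$, and the second to the image of
$\pi$. Inverting $\pi$ on that summand gives a global $2$-form $\sigma$ such that
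$\langle \pi, \sigma \rangle$ is a nonzero constant. By linear algebra
\[ \sigma \cup \langle \pi, c_1(L)^2 \rangle \cup c_1(L)^{n-2} \]
is then a nonzero multiple of $c_1(L)^n \neq 0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm0.3}}]
Write $D := a K_X + b L$ and
$\cD := \omega^{\otimes a} \otimes \cL^{\otimes b}$.

\medskip \noindent
(1) By Theorem \ref{thm0.2}, each graded piece of $B := B(a, b)$ is a free
$\C[[\hbar]]$-module of finite rank, and $B / \hbar B$ is the section ring of $D$.
That ring is a finitely generated domain \cite[Corollary 1.1.2]{BCHM}. Lifts of
its generators generate $B$, by Nakayama's lemma. The associated graded ring of $B$
for the $\hbar$-adic filtration is the noetherian domain $(B / \hbar B)[\hbar]$.
Since $B$ is complete in each degree, it is a domain, and its graded one-sided
ideals are finitely generated. Being $\mathbb{N}$-graded, $B$ is noetherian.

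The same reasoning applies to $\boplus_k \Gamma(X, \cL^{\otimes k})$. By Serre
vanishing its reduction agrees with the section ring of $L$ in large degrees.

\medskip \noindent
(2) Fix $k$. For $N \gg 0$ the bimodule
$\cD^{\otimes -k} \otimes \cL^{\otimes N}$ has a nonzero section, by Serre
vanishing. So (\ref{eq.frac}) gives $F(\cD) \subset F(\cL)$.

Now suppose $D$ is big. The bimodule $\cL^{\otimes -k} \otimes \cD^{\otimes N}$
lifts the divisor
\[ N D - k L = N a K_X + (N b - k) L . \]
For $N \gg 0$ this divisor has a nonzero section, and $N b > k$. The section lifts
by Theorem \ref{thm0.2}. So (\ref{eq.frac}) gives $F(\cL) \subset F(\cD)$.

\medskip \noindent
(3) By Lemma \ref{lem.unir} the number
\[ \tau := \inf \{ t \mid K_X + t L \text{ is pseudo-effective} \} \]
is positive. The $K_X$-minimal model program with scaling of $L$ ends with a Mori
fibration \cite[Corollary 1.3.3]{BCHM}. Its nef thresholds are rational and
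nonincreasing, and the last one is $\tau$. Let $X_i$ be the first model whose
threshold is $\tau$. There is a rational number $\tau' > \tau$ such that, for all
rational $t \in [\tau, \tau']$, the divisor $K_{X_i} + t L_i$ is nef, and its
sufficiently divisible multiples have the same sections as those of $K_X + t L$.
By the base point free theorem these divisors are semiample.

Choose $b / a \in (\tau, \tau')$ and $b' / a' = \tau$. Put $B := B(a, b)$ and
$B' := B(a', b')$. The divisor $a K_X + b L$ is big, so by (2) the function field
of $B$ is $F(\cL)$. By (1), the varieties $Y$ and $T$ are the images of $X_i$
under the contractions defined by $a K_{X_i} + b L_i$ and $K_{X_i} + \tau L_i$.

The morphism $h : X_i \to Y$ is birational. It contracts exactly the curves on
which both $K_{X_i} + \tau L_i$ and $K_{X_i} + \tau' L_i$ vanish. So these two
semiample divisors descend to $Y$, and we get a morphism $g : Y \to T$ with
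connected fibers. It follows that $K_{X_i} = h^* K_Y$, so $Y$ has canonical
singularities. The divisor $K_Y + \tau L_Y$ is trivial over $T$, and
$a K_Y + b L_Y$ is ample. Hence $-K_Y$ is ample over $T$. Since $K_X + \tau L$ is
not big, we have $\dim T < \dim Y$.

Finally, Theorem \ref{thm0.1} carries $\cA$ to a deformation $\cA_i$ of
$\OO_{X_i}$. By KV vanishing both $h$ and $g$ are $1$-acyclic. By Lemma
\ref{lem.push}, $\cA_Y := h_* \cA_i$ and $g_* \cA_Y$ are associative deformations
of $\OO_Y$ and $\OO_T$.
\end{proof}

\end{document}
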